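# The scaling limit of the planar minimal spanning tree is not conformally invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garban, Pete and Schramm constructed the scaling limit of the minimal spanning tree on the triangular lattice. They proved that it is invariant under translations, rotations and dilations, and conjectured that it is not conformally invariant. We prove the conjecture in a strong form: every non-affine conformal map, on any domain, sends the law of the tree to a singular law. In particular, the tree is locally singular with respect to the scaling limit of the uniform spanning tree. We also show that invasion percolation in domains is not conformally invariant.

## 1. Introduction

Give the sites of the triangular lattice independent labels $U(v)$, uniform on $[-\frac12,\frac12]$. Order the edges lexicographically by the larger and then the smaller label of their endpoints, and form the minimal spanning tree (MST).

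Aizenman, Burchard, Newman and Wilson [ABNW] constructed subsequential scaling limits of planar spanning trees. They suspected that the limits of the MST and of the uniform spanning tree (UST) differ. Garban, Pete and Schramm [GPS] proved that the MST above has a unique scaling limit, invariant under the maps $z\mapsto az+b$. Their Conjecture 8.1 states that this limit is not conformally invariant, that in particular it differs from the UST limit of [LSW], and that invasion percolation is not conformally invariant either.

The evidence consisted of Wilson's simulations [W] and a heuristic in the report [P], which calls this "the main remaining open problem". A conformal map rescales the near-critical labels by a factor that depends on position. However, the tree forgets most information about the labels, so this does not show that its law changes. For near-critical percolation itself, singularity with respect to the critical model is known [NW], as is convergence of the loop ensemble [Y]. To my knowledge, no part of the conjecture had been proved.

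Let $\mathcal T$ be the set of all paths of the limiting tree. It is a random closed set of curves, with the uniform metric modulo reparametrization. Write $\mathcal T|_V$ for the set of its curves contained in an open set $V$. For fixed $x\ne y$, it almost surely contains a unique curve $\gamma_{x,y}$ from $x$ to $y$. This curve is almost surely simple and avoids any other fixed point ([ABNW]; [GPS, Theorem 6.2 and §7]).

**Theorem 1.** *For every Möbius map $\varphi$ with $\varphi(\infty)\neq\infty$ there are $x,y$ such that $\varphi(\gamma_{x,y})$ and $\gamma_{\varphi(x),\varphi(y)}$ have different laws.*

**Theorem 2.** *Let $f$ be injective and holomorphic on a domain $D\subset\mathbb C$. If $f$ is not affine, the laws of $f(\mathcal T|_D)$ and $\mathcal T|_{f(D)}$ are mutually singular.*

**Corollary 3.** *Let $\mathcal S$ be a random closed set of curves in a disc, whose law is invariant under the conformal automorphisms of that disc. Then $\mathcal S|_V$ and $\mathcal T|_V$ have singular laws for every nonempty open subset $V$ of the disc. By [LSW], this applies to the free and wired UST limits.*

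**Theorem 4.** *The invasion cluster, started inside a Jordan domain and stopped at its boundary, has no conformally invariant scaling limit, even along a subsequence.*

**Idea of the proof.** Suppose five parallel strands of a branch pass through a tiny disc. They cut the surrounding annulus into ten sectors, and eight of these must essentially contain a closed critical crossing. The other two lie between arms that are joined inside the disc. They satisfy a weaker condition, because the MST tends to break an open cycle at its largest scale.

After inversion, the same picture can be realized with four sectors of the weaker kind. This leaves room to insert open bridges at an arbitrary set of scales, which makes the inverted event exponentially more likely. No MST exponent has to be computed.

The counting is an energy–entropy argument in the spirit of [BN]. Theorem 2 follows by summing many small biases, as in [NW], and decorrelating them by an exploration, as in [SS].

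## 2. Preliminaries

A site is *open* if $U\le0$ and *closed* otherwise. A set is *below $\lambda$* if all its labels are at most $\lambda$, and *above $\lambda$* if they all exceed $\lambda$. Lattice paths are simple. We write $\Gamma[p,q]$ for a subpath and $\Gamma(p,q)$ for its interior.

Let $\|\cdot\|$ be the norm whose unit ball $\Lambda$ is the hexagon spanned by the sixth roots of unity. Distances in §§2–5 use this norm. Put $\Lambda_m=m\Lambda$ and $A(r,R)=\{r\le\|z\|\le R\}$. A *crossing* of an annulus joins its two boundaries and meets them only at its ends.

Let $\alpha_j(r,R)$ be the critical polychromatic $j$-arm probability, and let $\alpha_4(m)$ be the four-arm probability from a site to distance $m$. The width of the critical window at scale $m$ is the decreasing function
$$\varepsilon(m)=\Big(\sum_{s\le m}s\,\alpha_4(s)\Big)^{-1}.$$
We use the generalized FKG inequality and the following facts. For (P1)–(P3) see [K, N, SW]. Fact (P4) is [GPS, Proposition 1.3].

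**(P1)** Arm probabilities are quasi-multiplicative. Prescribing the order of the colours, or landing zones, changes them by bounded factors. Moreover,
$$c(r/R)^{4/3}\le\alpha_4(r,R)\le C(r/R)^{6/5},\quad \alpha_5(r,R)\le C(r/R)^2,\quad \alpha_6(r,R)\le C(r/R)^{5/2}.$$
Hence $\varepsilon(m)\asymp (m^2\alpha_4(m))^{-1}$ and $c(r/R)^{4/5}\le\varepsilon(R)/\varepsilon(r)\le C(r/R)^{2/3}$ for $r\le R$.

**(P2)** At levels $|\lambda|\le M\varepsilon(m)$, the Russo–Seymour–Welsh (RSW) bounds hold up to scale $m$, with constants depending on $M$. If $|\lambda|\le\varepsilon(s)$, the crossing probabilities at levels $0$ and $\lambda$ of a parallelogram of fixed shape and size $s$ differ by at most $C|\lambda|/\varepsilon(s)$.

**(P3)** The probability that $\Lambda_{KR}$ contains a path of diameter at least $R$ that is below $-\varepsilon(m)$, or above $\varepsilon(m)$, is at most $C_Ke^{-cR/m}$.

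**(P4)** For $R\le m$, the probability that $A(r,R)$ has $j$ disjoint crossings, some below $M\varepsilon(m)$ and the others above $-M\varepsilon(m)$, with both kinds present, is at most $C_M\alpha_j(r,R)$.

### Taut paths

Paths of the MST are *minimax*: they minimize the largest label among paths with the same ends. A variant is more convenient. Call $\Gamma$ *taut* if each subpath minimizes the largest *interior* label among paths with the same ends, where $\max\emptyset=-\infty$.

In a finite graph, the path from $x$ to $y$ minimizing $\sum_v 2^{\operatorname{rank}U(v)}$ is taut. It cannot meet a closed circuit that surrounds an open circuit around $x$ and $y$. It therefore stabilizes as the graph increases to the lattice. Call the resulting taut path $\Gamma_{x,y}$.

**Lemma 5 (barriers).** *Let $v$ be a site of a taut path $\Gamma$, interior to a lattice hexagon $B$. Suppose both halves of $\Gamma\setminus\{v\}$ reach $\partial B$. Then on each side of $\Gamma$ there is a path in $B$ from a neighbour of $v$ to $\partial B$ that avoids $\Gamma$ and is above $U(v)$.*

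*Proof.* By tautness, the set $G=\{U<U(v)\}\cup(\Gamma\setminus\{v\})$ does not connect the two halves. Apply planar duality on each side of the crosscut of $B$ formed by $\Gamma$ through $v$. ∎

We call these two paths *barriers* of $v$.

**Lemma 6 (forcing).** *Let $H$ be a path from $a=w_0$ to $b=w_{k+1}$, with interior sites $w_1,\dots,w_k$ marked in this order. Suppose there are heights $h_i$ such that:*

1. *$H(w_{i-1},w_{i+1})$ is below $h_i$;*
2. *some path above $h_i$ and disjoint from $H$ joins a neighbour of $w_i$ on the left of $H$ to a neighbour on the right.*

*Then every taut path from $a$ to $b$ visits $w_1,\dots,w_k$ in order.*

*Proof.* Choose $i$ with $h_i$ maximal. The interior of $H$, and hence that of the taut path, is below $h_i$. The path in condition 2, together with $w_i$, is a circuit separating $a$ from $b$. So the taut path visits $w_i$. Split both paths at $w_i$ and use induction. ∎

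**Lemma 7.** *For fixed $x\ne y$, the curve $n^{-1}\Gamma_{nx,ny}$ converges in law to $\gamma_{x,y}$.*

*Proof.* The definitions give the following observation.

> $(*)$ If a taut path and a minimax path with common ends $p,q$ form a simple cycle, then its largest label is at $p$ or $q$.

Write $\Gamma=\Gamma_{nx,ny}$ and fix a small $\delta>0$. By RSW and (P3), outside an event of arbitrarily small probability, all paths considered stay in a box $\Lambda_{Kn}$, and no path in $\Lambda_{2Kn}$ of diameter $\delta n/10$ is below $-M\varepsilon(n)$ or above $M\varepsilon(n)$. By Lemma 5, $\Gamma$ is then below $M\varepsilon(n)$ between its first exit from $B(nx,\delta n)$ and its last entry into $B(ny,\delta n)$.

Let $\Gamma'$ be the subpath defined in the same way with $3\delta$ in place of $\delta$. Let $T$ be the MST path with the same ends.

Suppose $T[p,q]\cup\Gamma'[p,q]$ is a simple cycle of diameter at least $\delta n$, with largest label at $p$. Then $|U(p)|\le M\varepsilon(n)$. Also $p$ has five arms to distance $\delta n/4$: two along the cycle, two barriers, and one along $\Gamma$ away from $q$. The last arm avoids the cycle by tautness, so the five are disjoint. By (P4), the expected number of such sites is $O(n^2\cdot\varepsilon(n)\cdot n^{-2})\to0$. We may thus assume that all such cycles have diameter less than $\delta n$.

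List the common sites of $T$ and $\Gamma'$ in the order of $\Gamma'$. Retain those that come later on $T$ than all previously listed ones. Let $p,q$ be consecutive retained sites. Then $T[p,q]$ lies in the part of $T$ between two common sites consecutive on $\Gamma'$. Likewise $\Gamma'[p,q]$ lies in the part of $\Gamma'$ between $p$ and the next common site on $T$. Both subpaths have diameter at most $\delta n$, so $T$ and $\Gamma$ are within distance $C\delta n$.

Finally, with probability tending to one as $\delta\to0$, each of $B(nx,4\delta n)$ and $B(ny,4\delta n)$ is surrounded by an open circuit and then by a closed one, within distance $\sqrt\delta\, n$. Each open cluster spans a subtree of the MST. Hence all MST paths between the two balls are within $C\sqrt\delta\, n$ of one another. The convergence theorem of [GPS] finishes the proof. ∎

## 3. The main estimate

Indices of arcs, arms and sectors are taken modulo 10. Let
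$$I_j=\{z\in\partial\Lambda:|\arg z-\pi j/5|<\pi/20\}.$$
A *$j$-strand* is a curve, traversed in either direction, that starts and ends outside $\Lambda$ and visits $\{|z|<2^{-L}\}$. It must meet $\partial\Lambda$ only in $I_j$ before this visit, and only in $I_{11-j}$ after it. Let $E_L$ be the set of curves that contain $j$-strands for $j=1,\dots,5$ on non-overlapping time intervals. This set is open.

Let $W_i$ be the wedge $\{|\arg z-\pi(i-5)/5|\le\pi/30\}$. Let $F_L$ be the set of curves that contain, on non-overlapping time intervals, one subcurve for each of the five pairs $\{i,9-i\}$, such that:

- it starts and ends in $\{|z|\le\frac12\}$ and visits $\{|z|\ge2^{L+1}\}$;
- it meets $\{\frac34<|z|<\frac32\}$ only in $W_i$ on one side of this visit, and only in $W_{9-i}$ on the other.

The set $F_L$ is closed, and $z\mapsto1/z$ maps it into $E_L$.

Let $n$ be a power of two and $N=2^Ln$. Define
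$$E=\{N^{-1}\Gamma_{4N,-4N}\in E_L\},\qquad F=\{n^{-1}\Gamma_{n/4,-n/4}\in F_L\}.$$

**Proposition 8.** *There are $c,\kappa>0$ such that, for all large $L$ and then all large $n$,*
$$\mathbf P(F)\ge e^{-\kappa L}\qquad\text{and}\qquad\mathbf P(E)\le e^{-cL}\,\mathbf P(F).$$

*Proof of Theorem 1.* Lemma 7 and the portmanteau theorem give
$$\mathbf P(\gamma_{4,-4}\in E_L)\le e^{-cL}\,\mathbf P(1/\gamma_{1/4,-1/4}\in E_L),$$
and the right side is positive. This proves the theorem for $z\mapsto1/z$. Every non-affine Möbius map is obtained from this one by composing with affine maps, which preserve the law of $\mathcal T$. ∎

We prove Proposition 8 in the rest of §§3–5.

### Good scales

Given parameters $(M,\delta,K)$, let $\Pi(m)$ be the set of sites $v\in A(n,8m)$ that have four disjoint arms to distance $\|v\|/10$, two below $M\varepsilon(m)$ and two above $-M\varepsilon(m)$. Call $m$ *good* if:

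- **(G1)** $A(m/4,m)$ contains no path below $-M\varepsilon(m)$ of diameter at least $m/100$.
- **(G2)** No point of $\partial\Lambda_m\cup\partial\Lambda_{2m}$ has four disjoint arms from distance $\delta m$ to distance $m/10$, two below $M\varepsilon(m)$ and two above $-M\varepsilon(m)$.
- **(G3)** $|\Pi(m)|\le K/\varepsilon(m)$.

**Lemma 9.** *For all $\theta,\beta>0$ there are parameters, with $M$ as large as we wish, such that for large $L$ and $n$ the following holds. With probability at least $1-e^{-\beta L}$, at most $\theta L$ of the scales $2^kn$, $1\le k\le L$, are not good.*

*Proof.* By (P3), (G1) holds with probability close to one when $M$ is large. By (P4) and a union bound, (G2) fails with probability at most $C_M\delta^{1/5}$.

For dyadic $s$, let $X_s$ be $\varepsilon(s)$ times the number of sites of $A(s,2s)$ with four disjoint arms to distance $s/10$, two below $M\varepsilon(s/8)$ and two above $-M\varepsilon(s/8)$. We claim that every moment of $X_s$ is bounded uniformly in $s$.

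Take $p$ distinct sites, and let $d_1\le\dots\le d_{p-1}$ be the edge lengths of a shortest tree on them. Merge the sites into groups in this order. A group formed at length $d$ and merged again at length $d'$ has four arms from distance $2pd$ to distance $\min(d'/3,s/10)$. These annuli are disjoint. By (P1) and (P4), all $p$ sites are counted with probability at most $C\alpha_4(s)\prod_i\alpha_4(d_i)$. Summing over trees and positions gives at most $C\varepsilon(s)^{-p}$, which proves the claim.

We have $\varepsilon(m)|\Pi(m)|\le C\sum_{s\le8m}(s/m)^{2/3}X_s$. Thus (G3) holds with $K=CK'$ if $X_s\le K'(16m/s)^{1/2}$ for all dyadic $s\in[n,8m]$. The number of bad scales is therefore at most $\sum_{n\le s\le 8N}Y_s$, where
$$Y_s=2\log_2^+(X_s/K')+\mathbf 1\{\text{(G1) or (G2) fails at }s\}.$$
For any $u$, we can choose $M$, and then $\delta$ and $K'$, so that $\mathbf Ee^{uY_s}\le2$. The variables $Y_s$ with $\log_2s$ in a fixed class modulo 5 are independent. Hölder's and Markov's inequalities give
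$$\mathbf P\Big(\sum_s Y_s>\theta L\Big)\le2^{L+4}e^{-u\theta L/5}.$$
Take $u$ large. ∎

### Cut sets and pieces

The constant $\kappa$ in Proposition 8 is absolute, and is obtained independently in §5. Apply Lemma 9 twice with $\beta=\kappa+1$. The fraction $1/100$ gives the *middle parameters*. The fraction $\theta/2$, where $\theta$ is small and will be chosen last, gives the *end parameters*. Until the end of §5, the constants $c,C$ may depend on the middle parameters but not on $\theta$. The constants $c',C'$ may also depend on $\theta$.

A *cut set* is a sequence $m_j=2^{k_j}n$, $0\le j\le r$, in which

- $k_0\in[\theta L,2\theta L]$ and $k_r\in[L-2\theta L,L-\theta L]$;
- $J=\{k_1<\dots<k_{r-1}\}$ is a set of multiples of 10 in $[L/3,2L/3]$.

We use the end parameters at $m_0,m_r$ and the middle parameters at the other scales. The cut set is *good* if each $m_j$ is good. Put $\ell_j=-M_j\varepsilon(m_j)$, where $M_j$ is the value of $M$ used at $m_j$. For large $L$ we have $\ell_0\le\dots\le\ell_r<0$.

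The annuli $A(m_j,2m_j)$ are called *junctions*, and the annuli $A(2m_j,m_{j+1})$ are called *pieces*. Inside each piece, along each boundary, take a *layer* of width $\delta m/100$. Cut it radially into $O(1/\delta)$ *cells* of diameter at most $\delta m/10$. Here $m$ and $\delta$ belong to the adjacent junction.

A *layout* declares each cell *low* or *high*. It also selects, in each layer, ten distinct maximal runs $R_1,\dots,R_{10}$ of low cells, in counterclockwise order. There are at most $C'C^{|J|}$ layouts.

Fix a layout and a piece $A(2m,m')$, where $m=m_j$ and $m'=m_{j+1}$. Write $\ell=\ell_j$ and $\ell'=\ell_{j+1}$. Given disjoint crossings $P_1,\dots,P_{10}$ in counterclockwise order, let $S_i$ be the sector strictly between $P_i$ and $P_{i+1}$.

A site $v\in P_i$ is *guarded at height $h$* if each of the two sectors adjacent to $P_i$ contains either

- a path from a neighbour of $v$ to the outer boundary, or
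- a path from a neighbour of $v$ to the inner boundary, together with a crossing.

All these paths must be above $h$ and avoid the low cells.

The *piece event* is that $P_1,\dots,P_{10}$ can be chosen so that:

- **(a)** $P_i$ is below $\ell'$, and below $\ell$ within $\Lambda_{8m}$. It avoids the high cells, and its ends lie in the two runs $R_i$.
- **(b)** $S_i$ contains a crossing that avoids the low cells. This crossing is closed if $i\ne5,10$, and above $\ell$ if $i=5,10$.
- **(c)** Every $v\in P_i$ with $\|v\|\le m'/2$ and $U(v)>\ell$ is guarded at height $U(v)$.
- **(d)** Every subpath of $P_i$ that crosses $A(m'/4,m'/2)$ contains a site guarded at height $\ell'$.

This event depends only on the labels in the piece. It is preserved by lowering labels in low cells and raising labels in high cells. Let $\mathcal P$ be the intersection of all the piece events.

## 4. Cutting

Put $t=\varepsilon(N/L^2)$, so that $t\le|\ell_j|$ for all $j$ when $L$ is large. Let $\Omega$ be the event that no path in $\Lambda_N$ of diameter at least $N/10$ is below $-t$ or above $t$. By (P3), $\mathbf P(\Omega^c)\le Ce^{-cL^2}$.

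**Lemma 10.** *For each cut set,*
$$\mathbf P(E\cap\Omega\cap\{\text{the cut set is good}\})\le C'C^{|J|}\max_{\text{layouts}}\mathbf P(\mathcal P).$$

*Proof.* Work on the event on the left, and write $\Gamma=\Gamma_{4N,-4N}$.

**Step 1: arms and separating crossings.** The strands give five disjoint crosscuts of $\Lambda_N$. Follow them from their ten ends until they reach $\partial\Lambda_{2n}$. This gives crossings $\tilde P_1,\dots,\tilde P_{10}$ of $A(2n,N)$, which we call *arms* and orient outwards. Let $\tilde S_i$ be their sectors. By Lemma 5 and $\Omega$, the arms are below $t$ within $\Lambda_{N/2}$.

Let $i\ne5,10$. Then $\tilde P_i$ and $\tilde P_{i+1}$ lie on different crosscuts, so the part of $\Gamma$ between them visits $\partial\Lambda_N$. By tautness and $\Omega$, no path in $\Lambda_{N/2}$ with interior below $-t$ joins them. By duality, the sector between these two arms, stopped at $\partial\Lambda_{N/2}$, has a crossing above $-t$.

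Choose such a crossing $Q_i$ with the fewest open sites. Minimality and duality imply the following.

> $(**)$ Each open site of $Q_i$ lies on a path from $\tilde P_i$ to $\tilde P_{i+1}$ through this sector, whose other interior sites are open and off $Q_i$.

**Step 2: restriction to a piece.** Fix a piece $A(2m,m')$. The *trace* of an outward path is the part that ends at its first visit to $\partial\Lambda_{m'}$ and begins at its last earlier visit to $\partial\Lambda_{2m}$. Traces of disjoint crossings keep their cyclic order. Let $P_i$ be the trace of $\tilde P_i$. The trace of $Q_i$ then lies in $S_i$.

Let $v\in\Lambda_{m'/2}$ be a site on an arm, before that arm reaches $\partial\Lambda_{m'}$. We claim that the barriers from $v$ to $\partial\Lambda_N$ can be chosen to be above $\ell'$ outside $\Lambda_{3m'/4}$.

This is clear if $U(v)\ge\ell'$. Otherwise, enlarge the set $G$ in Lemma 5 by all sites outside $\Lambda_{3m'/4}$ with label at most $\ell'$. Suppose the enlarged set connects the two halves of $\Gamma$. Then some connecting path has its interior off $\Gamma$ and below $\ell'$, and it must use a new site. By tautness, the interior of the part of $\Gamma$ between its ends is also below $\ell'$. The resulting cycle contains $v$, leaves $\Lambda_{3m'/4}$, and has at most two sites with label greater than $\ell'$. This contradicts (G1) at $m'$, so duality gives the claim. We use such barriers from now on.

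A barrier of $v\in P_i$ stays in an adjacent sector until it meets the boundary of the piece.

A barrier that starts in $\tilde S_5$ cannot cross the crosscut containing $\tilde P_5$ and $\tilde P_6$. Hence its part after its last visit to $\partial\Lambda_{2n}$, or all of it if there is no such visit, lies in $\tilde S_5$. If it visits $\Lambda_{2m}$ before $\partial\Lambda_{m'}$, it therefore contains a crossing of $S_5$. The same holds for sector 10.

We select the following paths for this piece:

- the eight crossings $Q_i$;
- both barriers of each $v\in P_i$ with $8m<\|v\|\le m'/2$ and $U(v)>\ell$;
- for $i=5,10$, the barrier starting in $\tilde S_i$ of a site with label greater than $\ell$ on the first crossing of $A(m/4,m/2)$ by $\tilde P_i$. Such a site exists by (G1) at $m$.

**Step 3: the layout.** The selected paths avoid the arms. They are above $\ell$, and above $\ell'$ near $\partial\Lambda_{m'}$. Their ends are at distance more than $m/5$ from $\partial\Lambda_{2m}$ and more than $m'/5$ from $\partial\Lambda_{m'}$. By (G2), no cell meets both an arm and a selected path.

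Declare a cell low exactly when it meets some $P_i$. Every sector has a crossing that avoids the low cells, so each run of low cells meets only one $P_i$. Let $R_i$ be the run containing the end of $P_i$.

**Step 4: changing labels.** Put $Z_0=A(m_0,8m_0)$ and $Z_j=\{8m_{j-1}<\|v\|\le8m_j\}$ for $j\ge1$. Let $B_j$ consist of the arm sites in $Z_j$ with label greater than $\ell_j$, together with the open sites of the $Q_i$ in $Z_j$.

The labels in $B_j$ lie in $[\ell_j,|\ell_j|]$. Map this interval affinely onto $[-\frac12,-\frac14]$ at arm sites, and onto $[\frac14,\frac12]$ at sites of the $Q_i$. Call the new configuration $U'$.

In $U'$, the arms satisfy (a), the traces of the $Q_i$ are closed, and no label on a selected path has decreased. So (b) and (c) hold. By (G1), each subpath in (d) contains a site whose old label exceeded $\ell'$, and the barriers of this site give (d). Thus $U'\in\mathcal P$.

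Lowered sites had labels at most $t$, and raised sites had labels greater than $-t$. Hence $\Pi(m_j)$ can only shrink. On the other hand, in $U'$ the set $\Pi(m_j)$ still contains $B_j$. For an arm site, use the arm and two barriers. For a site of $Q_i$, use $Q_i$ and the path in $(**)$, continued along the two arms.

Fix the sets $B_j$ and the type of each of their sites. The map $U\mapsto U'$ is then injective, and multiplies measure by $\prod_j(8|\ell_j|)^{-|B_j|}$. Sum over all choices with $B_j\subset\Pi(m_j)$, computed in $U'$. For a given layout, the original event has probability at most
$$\mathbf P(\mathcal P)\prod_j(1+16|\ell_j|)^{K_j/\varepsilon(m_j)}\le\mathbf P(\mathcal P)\prod_je^{16M_jK_j},$$
where $K_j$ is the value of $K$ used at $m_j$. Summing over layouts proves the lemma. ∎

## 5. Gluing

**Lemma 11.** *For each cut set and layout there is an event $F_J\subset F$ with*
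$$\mathbf P(F_J)\ge c'e^{-C_0\theta L}c^{|J|}\,\mathbf P(\mathcal P),$$
*where $C_0$ is absolute. Events with different sets $J$ are disjoint.*

*Proof.* **Step 1: two local events.** In junction $j$, consider a cross made of a radial and a transversal lattice parallelogram. These two bars have length $3s$ and overlap in a central rhombus of side $s$.

The cross is a *bridge* if the transversal bar has an open lengthwise crossing and the radial bar has a lengthwise crossing above $\ell_j$. Take $s=m_j/1000$. The first crossing has probability bounded below. By (P3), the second has probability close to one, since $M_j$ is large. So a bridge has probability bounded below.

The cross contains a *gate* if the radial bar has a lengthwise crossing below $\ell_j$, and the transversal bar has a lengthwise crossing with exactly one open site. That site is the gate. It necessarily lies on the radial crossing.

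To bound this probability, first replace $\ell_j$ by $0$. Count the open sites in the middle of the rhombus that have two open arms along the radial bar and two closed arms along the transversal bar. By (P1), the mean count is at least $c/\varepsilon(s)$. By the moment bound in Lemma 9, its second moment is at most $C/\varepsilon(s)^2$. So the event at level $0$ has probability bounded below by an absolute constant. By (P2), the same holds at level $\ell_j$ if $s/m_j$ is a sufficiently small constant, depending on $M_j$.

**Step 2: the construction.** In junction $j$ and its adjacent layers, we require ten connected *low networks*, below $\ell_j$, alternating with ten connected *high networks*. They have the following properties.

- Low network $i$ contains a lengthwise crossing of the run $R_i$ in each adjacent layer.
- In each adjacent layer, high network $i$ contains closed lengthwise crossings of all runs of high cells between $R_i$ and $R_{i+1}$. The crossings belonging to one layer are joined to each other by closed paths.
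- Within the layers, low networks use only low cells and high networks use only high cells.
- There is a circuit around the origin, called *ring $j$*, that is closed except for ten gates, one on each low network. Its arc between gates $i$ and $i+1$ belongs to high network $i$.
- If $0<j<r$ and $i\in\{2,5,7,10\}$, an open path joins low networks $i$ and $i+1$. It crosses high network $i$ at a bridge.
- The high networks are closed except at the bridges, where they are above $\ell_j$.

Continue the networks of junction $0$ inwards into $\{|z|<n/2\}$, keeping the low ones below $\ell_0$ and the high ones closed. In the annulus $\{3n/4\le|z|\le3n/2\}$, low network $i$ runs inside $W_i$. High network $i$ contains a circuit around the part of this annulus between $W_i$ and $W_{i+1}$.

Inside $\{|z|<n/2\}$, join the low networks in the pairs
$$(2,3),\quad(5,6),\quad(7,8),\quad(10,1).$$
End low networks 4 and 9 with small circuits around $n/4$ and $-n/4$, respectively. Join high networks $1,3,4,6,8,9$ to one another.

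Continue the networks of junction $r$ outwards into $\{|z|>2N\}$, keeping the low ones open and the high ones closed. There, within distance $CN$ of the origin, join low network $i$ to low network $9-i$, and high network $i$ to high network $8-i$.

This picture can be drawn with crossings only at gates and bridges. Realize it by RSW crossings in thin tubes, attached transversally to the ends of the bars. The two local events are monotone in each of the four ends of the cross, so the generalized FKG inequality applies.

Each middle junction costs a factor $c$, and the two end junctions cost $c'$. The continuations span $O(\theta L)$ dyadic scales. By (P2), each scale costs an absolute constant, apart from a number of scales near $m_0$ that is bounded in terms of $\theta$. The construction thus has probability at least $c'e^{-C_0\theta L}c^{|J|}$.

Let $F_J$ be its intersection with $\mathcal P$. Condition on all labels outside the layers. Both events are then decreasing in low cells and increasing in high cells, so Harris's inequality applies. Their conditional probabilities depend on disjoint sets of labels. This proves the lower bound on $\mathbf P(F_J)$.

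**Step 3: a path with marks.** A path in $S_i$ that avoids low cells and traverses a layer meets high network $i$. Let *spine $i$* be the union of all high networks numbered $i$ and the crossings (b) of the sectors $S_i$. It is connected and above $\ell_0$. Its part from junction $j$ outwards is above $\ell_j$.

Spines $1,3,4,6,8,9$ are closed. They are joined near the origin, and the outer joins attach the other four high networks of junction $r$ to them. So all ten high networks of junction $r$ lie in one connected closed set, which we call the *wall*.

Similarly, let *leg $i$* be the union of the low networks numbered $i$ and the crossings $P_i$. By (a) and (b), the legs are connected, and are disjoint apart from the prescribed joins.

The path $\Gamma_{n/4,-n/4}$ has a subpath $\Gamma$ from a site $a$ on the small circuit of leg 4 to a site $b$ on that of leg 9. Choose an open path $H$ from $a$ to $b$ that runs through the legs in the order
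$$4,\ 5,\ 6,\ 3,\ 2,\ 7,\ 8,\ 1,\ 10,\ 9.$$
Between consecutive low networks of leg $i$, let it follow a subpath of $P_i$.

Mark sites on each leg of $H$ as follows, reading the leg outwards.

- Mark its gate on ring $0$, with height $\ell_0$.
- In the piece $A(2m_j,m_{j+1})$, take a site supplied by (d) on the first crossing of $A(m_{j+1}/4,m_{j+1}/2)$ by the chosen subpath of $P_i$. Mark it with height $\ell_{j+1}$. Also mark each earlier site $v$ of this subpath whose label exceeds $\ell_j$ and all preceding labels of the subpath. Give it height $U(v)$.
- Mark its gate on ring $r$, with height $0$.

Heights are nondecreasing outwards. The height of each mark bounds all labels on its leg up to, but excluding, the next mark. The inner joins are below $\ell_0$, and the outer joins are open. This gives condition 1 of Lemma 6.

A marked site in a piece is far from the layers by (a). By (c) or (d), it is guarded at its height $h$. On each side of $H$, its guarding paths connect it above $h$ to a high network of the next junction. If they pass through the inner boundary, we use the closed connections between the crossings of that layer. The spines then lead to the wall, still above $h$. A marked gate is likewise joined to the wall on both sides, through its ring and the spines. All these connections avoid $H$, which gives condition 2.

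By Lemma 6, $\Gamma$ visits all the marks in order.

**Step 4: $F_J\subset F$.** Since $H$ is open, so is $\Gamma$. It therefore meets rings $0$ and $r$ only at their gates, once each. Let $g_i$ be the gates of ring $0$.

Between $g_i$ and $g_{9-i}$, the path $\Gamma$ visits ring $r$, so it stays outside ring $0$. Each of the two cyclic intervals between legs $i$ and $9-i$ contains a closed spine. Hence this part of $\Gamma$ reaches $\{|z|\ge2N\}$.

The remaining parts of $\Gamma$ join $a$ to $g_4$, join $g_9$ to $b$, or join the two gates of an inner pair. By tautness they are below $\ell_0$, so they avoid every spine. They stay inside ring $r$, and so must visit $\{|z|\le n/2\}$. From $g_i$ to the nearest such visit, $\Gamma$ is confined between spines $i-1$ and $i$. It thus meets $\{3n/4<|z|<3n/2\}$ only in $W_i$. This gives the five subcurves required for $F$.

**Step 5: disjointness.** Let $k\in[L/3,2L/3]$ be a multiple of 10, and put $m=2^kn$. Count the open clusters of the annulus $A(m/2,4m)$ that cross it.

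If $k\notin J$, the annulus lies in a piece. Then (a) and (b) give at least eight such clusters.

If $k\in J$, every open crossing passes through a gate, and so meets a low network. The four bridges leave at most six such clusters.

The configuration therefore determines $J$. ∎

*Proof of Proposition 8.* First use the construction with no pieces and no bridges. Take two junctions at scales $2^{10}n$ and $2^{12}n$, joined directly by tubes, with low level $-\varepsilon(n)$. Steps 3 and 4 apply with only the gates marked. This gives $\mathbf P(F)\ge e^{-\kappa L}$ with $\kappa$ absolute.

Now choose the best layout for each cut set. Lemmas 10 and 11 give a constant $a>0$, independent of $\theta$, such that
$$\mathbf P(F_J)\ge c'e^{-C_0\theta L}a^{|J|}\,\mathbf P(E\cap\Omega\cap\{\text{the cut set is good}\}).$$
Outside an event of probability $3e^{-(\kappa+1)L}$, the event $\Omega$ holds, there are good choices of $k_0$ and $k_r$, and at least $L/50$ of the permitted middle scales are good. In that case the sum of $a^{|J|}$ over sets $J$ of good middle scales is at least $(1+a)^{L/50}$.

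Sum over $J$, using disjointness, and over the at most $L^2$ pairs $(k_0,k_r)$:
$$L^2\,\mathbf P(F)\ge c'e^{-C_0\theta L}(1+a)^{L/50}\big(\mathbf P(E)-3e^{-(\kappa+1)L}\big).$$
Choose $\theta$ with $C_0\theta<\frac1{100}\log(1+a)$. Since $e^{-(\kappa+1)L}\le e^{-L}\mathbf P(F)$, the proposition follows. ∎

## 6. Singularity

Call a bounded function $\Psi$ of a set of curves an *observable* in a disc $B$ if it is Lipschitz in the following sense. Whenever each curve of either of two sets that lies in $B$ is within distance $d$ of a curve of the other set, the two values of $\Psi$ differ by at most a constant times $d$. In particular, $\Psi$ depends only on the curves in $B$.

Let $\tau_c(z)=z/(1-cz)$, so that $\tau_c\tau_{c'}=\tau_{c+c'}$.

**Lemma 12.** *There are an observable $\Psi$ and a complex number $b\neq0$ such that, as $c\to0$,*
$$\mathbf E\Psi(\tau_c\mathcal T)=\mathbf E\Psi(\mathcal T)+\operatorname{Re}(bc)+o(|c|).$$

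*Proof.* Consider Lipschitz functions $\Phi(\mathcal S)$ of finitely many truncated distances $\min(\operatorname{dist}(\gamma_i,\mathcal S),s)$, where the $\gamma_i$ are fixed curves in $\mathbb C$. Let $K_\Phi$ be the closed $s$-neighbourhood of $\bigcup_i\gamma_i$. The functions with $K_\Phi\subset V$ determine the law of $\mathcal S|_V$.

The map $g_\Phi(c)=\mathbf E\Phi(\tau_c\mathcal T)$ is locally Lipschitz. If it has a nonzero derivative at some $c_0$ with $-1/c_0\notin K_\Phi$, then $\Psi=\Phi\circ\tau_{c_0}$ is the required observable.

Suppose this never happens. By Rademacher's theorem, $g_\Phi(1)=g_\Phi(0)$ whenever $-1$ lies in the unbounded component of $\mathbb C\setminus K_\Phi$. So $\tau_1\mathcal T$ and $\mathcal T$ have the same law in every bounded open set whose closure neither contains $-1$ nor separates it from $\infty$.

For $x,y\neq-1$, the curve $\gamma_{x,y}$ is almost surely a simple arc avoiding $-1$. It therefore lies in one of a fixed countable family of such sets. Hence it has the same law as the curve from $x$ to $y$ in $\tau_1\mathcal T$. This contradicts Theorem 1. ∎

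**Lemma 13.** *For each small $r>0$, let $u$ range over a $cr$-separated subset of a fixed bounded set. Let $\Psi_{u,r}$ be uniformly bounded observables in $B(u,Cr)$, and put*
$$S_r=r\sum_u\big(\Psi_{u,r}(\mathcal T)-\mathbf E\Psi_{u,r}(\mathcal T)\big).$$
*Then $\sup_r\mathbf ES_r^2<\infty$, and $\mathbf E[S_rS_{r'}]\to0$ as $r\to0$ for each fixed $r'$.*

*Proof.* We work on the lattice of mesh $1/n$, and let $n\to\infty$ before any other limit.

**Variance.** For $k\ge2$, let $\Psi_u^k$ be the observable evaluated on the MST of the sites in $B(u,2^kCr)$. Let $H_u^k$ be the event that, at some level, there are four alternating arms from radius $2Cr$ to radius $2^kCr$ around $u$.

An edge belongs to an MST exactly when lighter edges do not connect its ends. Suppose that enlarging the graph beyond $B(u,2^kCr)$ changes the status of an edge in $B(u,Cr)$. Then its ends lie in distinct clusters of lighter edges in $B(u,2^kCr)$, both reaching the boundary, so $H_u^k$ occurs. Thus $\Psi_u^k=\Psi_u^{k+1}=\Psi_{u,r}$ off $H_u^k$.

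Apply (P4) to levels in the critical window of scale $2^{15k/16}Cr$, and (P3) to all other levels. This gives $\mathbf P(H_u^k)\le C2^{-9k/8}$.

Put $\Delta_u=\Psi_u^{k+1}-\Psi_u^k$ and $d=|u-v|/r$. The variables $\Delta_u,\Delta_v$ are independent if $d$ exceeds a constant times $2^k$. Otherwise, using the arm events in disjoint discs around $u$ and $v$,
$$|\operatorname{Cov}(\Delta_u,\Delta_v)|\le C\min(2^{-9k/8},d^{-9/4}).$$
The sum over $v$ is $O(2^{-k/8})$. Let $S_r^k$ be the centred sum formed from the $\Psi_u^k$. Then
$$\|S_r-S_r^k\|_2\le C2^{-k/16}.$$
For fixed $k$, finite-range dependence bounds $\|S_r^k\|_2$. This proves the first claim.

**Decorrelation.** Put $Z=S_{r'}$ and fix $\delta>0$. Let $\mathcal N$ be the $\delta^2$-neighbourhood of the lines of a square grid of mesh $\delta$. Every MST path is within $C\delta$ of an MST path whose ends lie next to these lines.

Choose a large box, and then $M$, so that the following hold with probability at least $1-\delta$. All MST paths with ends near the region on which $Z$ depends stay in the box. No path of diameter $\delta^2/10$ in the doubled box is above $M\varepsilon(n)$.

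Each site of the box outside $\mathcal N$ with label greater than $M\varepsilon(n)$ is then surrounded by a small circuit below $M\varepsilon(n)$. A minimax path between grid points avoids such a site. We can therefore compute all these paths by exploring, within the box, the set $\mathcal N$ and the clusters below $M\varepsilon(n)$ that touch it, and taking the minimal spanning forest of the explored set. So the exploration determines a bounded variable $Z'$ with $\|Z-Z'\|_2\le C\sqrt\delta$.

Split $S_r^k$ into $C_k$ sums $Y=\sum_BY_B$. In each sum, the $Y_B$ are centred, bounded by $Cr$, and depend on disjoint discs $B$. Given the exploration, untouched discs keep their original law. The terms for the touched discs, in the order they are touched, are martingale increments. Hence
$$|\mathbf E[Z'Y]|\le C\Big(r^2\sum_B\mathbf P(B\text{ is touched})\Big)^{1/2}.$$
For small $r$, only $O(\delta r^{-2})$ discs lie within $\delta^2$ of $\mathcal N$. By (P2), every other disc is touched with probability tending uniformly to zero as $r\to0$. Therefore
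$$\limsup_{r\to0}|\mathbf E[S_rZ]|\le C_k\sqrt\delta+C2^{-k/16}.$$
Let $\delta\to0$ and then $k\to\infty$. ∎

*Proof of Theorem 2.* Take $\Psi$ and $b$ from Lemma 12, and put $q=f''/(2f')$. Since $f$ is not affine, there are a disc $B\Subset D$ and a unit complex number $\omega$ with $\operatorname{Re}(b\omega q)>0$ on $B$. For a set $\mathcal S$ of curves in $f(D)$ and small $r$, define
$$X_r(\mathcal S)=r\sum_{u\in r\mathbb Z^2\cap B}\left[\Psi\Big(\frac{\mathcal S-f(u)}{r\omega f'(u)}\Big)-\mathbf E\Psi(\mathcal T)\right].$$
Affine invariance gives $\mathbf EX_r(\mathcal T|_{f(D)})=0$.

Uniformly for $u\in B$ and bounded $\zeta$,
$$\frac{f(u+r\omega\zeta)-f(u)}{r\omega f'(u)}=\tau_{r\omega q(u)}(\zeta)+O(r^2).$$
Since $(\mathcal T-u)/(r\omega)$ has the law of $\mathcal T$, Lemma 12 gives
$$\mathbf EX_r\big(f(\mathcal T|_D)\big)\longrightarrow\int_B\operatorname{Re}(b\omega q)>0.$$

Lemma 13 applies under both laws. Choose $r_j\to0$ so fast that $|\operatorname{Cov}(X_{r_i},X_{r_j})|\le2^{-j}$ for $i<j$, under both laws. The averages $k^{-1}\sum_{j\le k}X_{r_j}$ then have variance $O(1/k)$. Along the squares $k$, they converge almost surely to different constants under the two laws. ∎

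*Proof of Corollary 3.* Take the disc to be the unit disc, and choose a disc $V'\Subset V$. For small real $a$, put $\varphi_a(z)=(z+a)/(1+az)$. By Theorem 2, the laws of $(\varphi_a\mathcal T)|_{V'}$ are pairwise singular. The law of $\mathcal S|_{V'}$ is therefore singular to all but countably many of them. Choose such an $a$ with $\varphi_a^{-1}(V')\subset V$, and apply $\varphi_a^{-1}$. ∎

## 7. Invasion percolation

Invasion starts from a site and repeatedly adds the lightest edge leading to a new site. For small $\rho$, consider the Jordan domain
$$D=\{|z|<3\}\setminus\{|z|\ge\rho,\ \min(|\arg z|,|\arg(-z)|)\le\pi/12\}.$$
It consists of two rooms of opening angle $5\pi/6$, joined by a neck of width $2\rho$. The harmonic measure, seen from $i$, of the lower arc of $\{|z|=3\}$ is at least $c\rho^{12/5}$: each room contributes a factor $\rho^{6/5}$.

Suppose the stopped cluster had a conformally invariant limit, as a compact subset of the closed domain. In the disc, started from the centre, it would be rotation invariant and would touch the circle. It would thus meet each boundary arc with probability at least the harmonic measure of that arc, and the same would hold in $D$. So Theorem 4 follows from the next estimate.

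**Proposition 14.** *Let $G=\{z\in D:\operatorname{Im}z<0,\ |z|\ge2\}$. On the lattice of mesh $1/n$,*
$$\limsup_{n\to\infty}\mathbf P(\text{invasion from }i\text{ reaches }G\text{ before leaving }D)\le C\rho^{5/2}\log^5(1/\rho).$$

*Proof.* Take the sites of $D\setminus G$ and their outside neighbours. Join the latter to a new vertex $\partial$ with label $-\infty$. Let $X$ be the first outside site invaded. Let $T$ be the invasion path from $i$ to $X$, followed by $\partial$, and let $\Gamma$ be a taut path from $i$ to $\partial$.

Each terminal segment of $T$ is minimax, since a lower route would have been invaded first. As in Lemma 5, each interior site $v$ of $\Gamma$ in $D\setminus G$ lies on a circuit surrounding the earlier part of $\Gamma$. The other sites of this circuit are off $\Gamma$ and above $U(v)$.

Let $p$ be the last site of $T[i,X]$ that lies on $\Gamma$. We first show that $\operatorname{diam}T[p,X]<1/10$ with probability tending to one.

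With probability tending to one as $\delta\to0$, there is an open circuit $O$ around $B(i,\delta)$, surrounded by a closed circuit in $D\setminus G$. After their last visits to $O$, both paths pass through the site whose label is the minimax level from $O$ to $\partial$. So $p$ lies outside $O$.

Suppose $\operatorname{diam}T[p,X]\ge1/10$. By $(*)$, $p$ has the largest label on the cycle $T[p,\partial]\cup\Gamma[p,\partial]$. Choose $M$ large using (P3). Outside an event of small probability, $|U(p)|\le M\varepsilon(n)$, and $p$ has four arms as in (P4) to distance $\delta/4$. These are the earlier part of $\Gamma$, the path $T[p,X]$, and the two directions along the circuit of $p$.

The expected number of such sites within $\delta'$ of the boundary of $D\setminus G$ is $O_{\delta,M}(\delta')$. For sites farther from the boundary, $\Gamma[p,\partial]$ supplies a fifth arm, so their expected number tends to zero with the mesh. Let $n\to\infty$, then $\delta'\to0$, $M\to\infty$ and $\delta\to0$. This proves the claim.

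It remains to bound the probability that $\Gamma$ comes within $1/10$ of $G$. Put $k=\log^2(1/\rho)$ and $t=\varepsilon(n/k)$. Outside an event of probability $Ce^{-ck}$, no path of diameter $1/10$ in $B(0,4)$ is below $-t$ or above $t$. Then $\Gamma$ is below $t$ in $B(0,1/2)$. It also has a site $w$ in the lower room with $|w|\ge1$ and $U(w)>-t$.

The path $\Gamma[i,w]$ passes through the neck. The circuit of $w$ surrounds $i$, so it passes through the neck twice. This gives six disjoint crossings of the annulus $\{2\rho\le|z|\le1/k\}$, two below $t$ and four above $-t$. By (P4), the probability of this is at most $C(k\rho)^{5/2}$. ∎
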